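\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\HF{\mathit{HF}}
\def\HFhat{\widehat{\mathit{HF}}}
\def\CFK{\mathit{CFK}}
\def\s{\mathfrak{s}}
\def\spinc{\operatorname{spin}^c}
\def\varep{\varepsilon}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\CPbar{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}

\title[The mapping cone as a knot trace invariant]{The Heegaard Floer mapping cone as a knot trace invariant, shake genus, and exotic traces}
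\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every integer $n$, we prove that the oriented $n$-trace of a knot determines each piece $(A_s,v_s,h_s)$ of the Heegaard Floer mapping cone over $\F[[U]]$, up to torsion summands on which $v_s$ and $h_s$ vanish. It also determines the direct sum of these summands. This contains the trace invariance of $\nu$ and $|\varep|$, due to Hayden--Mark--Piccirillo and Hom--Wan, and implies that all $V_s$, $\nu^+$, and $\HF^+$ of every surgery are trace invariants. We deduce from the proof that $\nu^+$ bounds the shake genus for every framing. We also show that Yasui's pairs of traces are exotic for every companion $K$ when $m\geq 0$ and $n<2\tau(K)$, and we disprove the conjecture of Hom and Wan about these pairs.
\end{abstract}

\maketitle

\section{Introduction}

The mapping cone formula \cite{OS-integer, OS-rational} computes the Heegaard Floer homology of all surgeries on a knot $K\subset S^3$, and many concordance invariants are read off from it. We ask how much of it is determined by a single trace $X_n(K)$, that is, by the smooth oriented $4$-manifold built from $B^4$ and one $n$-framed $2$-handle along $K$. Hayden, Mark, and Piccirillo \cite{HMP} showed that the trace determines $\nu(K)$ apart from one exceptional case. Hom and Wan \cite[Theorems 1.1 and 1.2]{HW} removed the exception and proved the same for $|\varep(K)|$. Both invariants come from the hat version of the mapping cone. We prove a trace invariance theorem for the whole minus version.

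Let $R=\F[[U]]$, where $\F=\Z/2\Z$. The mapping cone is assembled from triples
\[ \cA_s(K)=(A_s,v_s,h_s), \qquad s\in\Z, \]
where $A_s$ is a finitely generated, free, graded complex over $R$, and $v_s,h_s\colon A_s\to R$ are chain maps of degrees $0$ and $-2s$. Two such triples are \emph{equivalent}, written $\simeq$, if some graded homotopy equivalence between the complexes intertwines both maps up to homotopy. A \emph{torsion complex} is a finitely generated, free, graded complex $T$ whose homology is a torsion module. We add $T$ to a triple by letting both maps vanish on it.

\begin{theorem}\label{thm:main}
Let $n$ be any integer, and suppose that $X_n(K)\cong X_n(K')$. Then for every $s\in\Z$ there are a triple $\cE_s$ and torsion complexes $T_s$, $T'_s$, the latter zero for $|s|\gg0$, such that
\[ \cA_s(K)\simeq \cE_s\oplus T_s \qquad\text{and}\qquad \cA_s(K')\simeq \cE_s\oplus T'_s. \]
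Moreover, for each $i\in\Z/n\Z$, the $\Z/2\Z$-graded complexes $\bigoplus_{s\equiv i}T_s$ and $\bigoplus_{s\equiv i}T'_s$ are homotopy equivalent.
\end{theorem}

Thus every invariant defined by the image of $(v_s,h_s)$ on homology, over $R$ or over $R/U^k$, is a trace invariant. The case $k=1$ gives $\nu$ and $|\varep|$. Further examples are the invariants $V_s$ \cite{NiWu}, $\nu^+$ \cite{HomWu}, and Truong's invariants $\nu_k$ \cite{Truong}, which interpolate between $\nu_1=\nu$ and $\nu^+$.

\begin{corollary}\label{cor:V}
For any integer $n$, the oriented trace $X_n(K)$ determines $V_s(K)$ for all $s$, $\nu^+(K)$, $\nu_k(K)$ for all $k\geq1$, and $|\varep(K)|$.
\end{corollary}

Extending work of Baldwin and Sivek \cite{BS}, Hom and Wan showed that the trace determines the dimension of $\HFhat$ of every nonzero surgery. Theorem \ref{thm:main} also recovers the module structure, the correction terms, and the maps induced by all the other traces.

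\begin{corollary}\label{cor:HF}
Suppose that $X_n(K)\cong X_n(K')$ for some $n$. Then for every $r\in\Q$,
\[ \HF^+(S^3_r(K))\cong \HF^+(S^3_r(K')) \]
as $\Z/2\Z$-graded $\F[U]$-modules. If $r\neq0$, the two surgeries have the same $d$-invariants. If $r\in\Z$, the isomorphism can be chosen to intertwine the maps induced by $X_r(K)$ and $X_r(K')$ in every $\spinc$ structure.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} is sharp in the following two respects.
\begin{enumerate}
\item For each $n\neq0$, the individual summands $T_s$ are not trace invariants. Indeed, the graded complexes $A_s$ determine the Alexander polynomial, and there are knots with the same $n$-trace and different Alexander polynomials; see for example \cite{KM}.
\item The complexes $\CFK^\infty(K)$ and $\CFK^\infty(K')$ need not agree up to acyclic summands, because $\tau$ is not a $0$-trace invariant \cite{HMP}.
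\end{enumerate}
\end{remark}

The proof also gives genus bounds. The \emph{$n$-shake genus} $g^n_{sh}(K)$ is the least genus of a smoothly embedded surface generating $H_2(X_n(K))$.

\begin{theorem}\label{thm:shake}
For every knot $K$ and every integer $n$,
\[ |\tau(K)|\leq\max\{\nu^+(K),\nu^+(-K)\}\leq g^n_{sh}(K). \]
In particular, if $g^n_{sh}(K)=0$ for some $n$, then $\CFK^\infty(K)$ is the complex of the unknot plus an acyclic summand.
\end{theorem}

The bound $\nu(K)\leq g^n_{sh}(K)$ appears in \cite{HMP} for $n=0$ and for $2-2\nu(K)<n\leq 2\nu(K)-2$. For $n=0$, see also \cite{CR} and the bound from $V_0$ in \cite[Theorem 1.4]{CG}.

Lastly, we consider Yasui's satellite patterns $P_{n,m}$ and $Q_{n,m}$ \cite{Yasui}, drawn in \cite[Figure 1]{HW}. The $n$-traces of $P_{n,m}(K)$ and $Q_{n,m}(K)$ are always homeomorphic. Hom and Wan conjectured that they are never diffeomorphic unless $K$ is the unknot and $m=n=0$ \cite[Conjecture 1.5]{HW}.

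\begin{theorem}\label{thm:Yasui}
Let $K$ be any knot in $S^3$, and let $X=X_n(P_{n,m}(K))$ and $X'=X_n(Q_{n,m}(K))$.
\begin{enumerate}
\item\label{it:exotic} If $m\geq0$ and $n<2\tau(K)$, then $X$ and $X'$ form an exotic pair.
\item\label{it:m} If $m=-1$ or $m=-2$, then $X\cong X'$ for every $n$.
\item\label{it:slice} If $K$ is slice and $n\in\{0,\,2,\,m,\,m+1,\,m+2,\,m+3\}$, then $X\cong X'$.
\end{enumerate}
\end{theorem}

So the conjecture fails for every $K$ and $n$, and the inequality in \eqref{it:exotic} cannot be relaxed to $n\leq2\tau(K)$. We do not decide the pairs outside these three families.

\begin{remark}\label{rem:compare}
We compare Theorem \ref{thm:Yasui} with earlier work.
\begin{enumerate}
\item Part \eqref{it:exotic} is proved in \cite[Theorem 1.3]{HW} when $\varep(K)\in\{0,1\}$, following \cite{Yasui, HMP, RW}. The new case is $\varep(K)=-1$. For $m=0$, the invariants $\nu$ and $|\varep|$ of the two satellites agree in that case.
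\item Sinha and Tsypin \cite{ST} observed that $P_{n,-1}$ is concordant to the core of the solid torus. Earlier examples of boundary twists that extend, similar in spirit to \eqref{it:m} and \eqref{it:slice}, are in \cite{Akbulut, Yasui}.
\item Parts \eqref{it:m} and \eqref{it:slice} contradict the assertion about $n>0$ in \cite[Theorem 1.3(1)]{HW}, as well as assertions about $n>0$ and about $m=-2$ in \cite{ST}. Those assertions rest on computations giving $\varep(P_{n,m}(O))\neq0$, where $O$ is the unknot. Remark \ref{rem:check} gives an independent check that $\varep(P_{n,m}(O))=0$ for $n>0$. The trace invariance theorems of \cite{HW} are not affected.
\end{enumerate}
\end{remark}

All diffeomorphisms preserve orientation. Floer homology has coefficients in $\F$, and $\HF^-$ is completed with respect to $U$. A graded $R$-module means the completion of a graded $\F[U]$-module, and $\Tor M$ denotes the torsion submodule of $M$.

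\section*{Organization}
In Section \ref{sec:mapcone}, we encode $\cA_s(K)$ by a family of linear relations, and recover part of this family from the maps induced by the trace. In Section \ref{sec:torsion}, we recover the rest by using the trace and its reverse together, and we prove Theorem \ref{thm:main} and its corollaries. Theorem \ref{thm:shake} is proved in Section \ref{sec:shake}, and Theorem \ref{thm:Yasui} in Section \ref{sec:exotic}.

\section{The mapping cone and cobordism maps}\label{sec:mapcone}

\subsection{Background}
Let $C$ be the completion of $\CFK^\infty(K)$, and let $A_s=C\{i\leq0,\ j\leq s\}$. Each of $C\{i\leq0\}$ and $C\{j\leq s\}$ is homotopy equivalent to $R$, with generator in degree $0$ and $2s$ respectively. The inclusions of $A_s$ into these two complexes define $v_s$ and $h_s$. On homology, their images are $U^{V_s}R$ and $U^{V_{-s}}R$, where $V_s$ is non-increasing and $V_{-s}=V_s+s$. The map $v_s$ is a homotopy equivalence for $s\geq g(K)$, and $h_s$ is one for $s\leq -g(K)$.

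Put $B_s=R$, and define
\[ D_n\colon \prod_{s\in\Z}A_s\to\prod_{s\in\Z}B_s \]
using $v_s\colon A_s\to B_s$ and $h_s\colon A_s\to B_{s+n}$. For every integer $n$, the homology of the cone of $D_n$ is $\HF^-(S^3_n(K))$, and the splitting by $s$ mod $n$ is the splitting by $\spinc$ structures. The generator of $B_s$ corresponds to
\[ y_s=F_{X_n,\s_s}(1), \qquad \langle c_1(\s_s),\sigma\rangle+n=2s, \]
where $\sigma$ is the generator of $H_2(X_n(K))$ given by the orientation of $K$. See \cite{OS-integer}, and \cite{MO} for the completed minus version.

Reversing a knot does not change the homotopy type of $C$. We may therefore assume that a diffeomorphism $X_n(K)\cong X_n(K')$ preserves $\sigma$, so that it preserves each class $y_s$. We also use that $-X_n(K)=X_{-n}(-K)$.

\subsection{Linear relations}
Let
\[ M_s=H_*(C\{i\leq0\text{ or }j\leq s\}). \]
By the Mayer--Vietoris sequence, this is the homology of the cone of $(v_s,h_s)\colon A_s\to R^2$. Let $p_s,q_s\in M_s$ be the images of the two generators of $R^2$, of degrees $0$ and $2s$. The module $M_s$ has rank one, it is free for $|s|\geq g(K)$, and neither $p_s$ nor $q_s$ is torsion. For $s\geq0$, the kernel of $R^2\to M_s$ is generated by $U^{V_s}(1,U^s)$. Hence
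\begin{equation}\label{eq:e}
e_s=p_s+U^sq_s \quad\text{is torsion, with annihilator } U^{V_s}R.
\end{equation}

Fix $k\geq1$ and let $R_k=R/U^k$. This ring is injective as a module over itself. Define the graded submodule
\[ \Gamma_s=\Gamma_s(K)=\im\big((v_s,h_s)_*\colon H_*(A_s/U^k)\to R_k^2\big), \]
where we suppress $k$ from the notation.

\begin{lemma}\label{lem:Gamma}
The submodules $\Gamma_s$ have the following properties.
\begin{enumerate}
\item\label{it:height} $(a,b)\in\Gamma_s$ if and only if $ap_s+bq_s\in U^kM_s$.
\item\label{it:moves} If $(a,b)\in\Gamma_s$, then $(b,a)\in\Gamma_{-s}$, $(a,Ub)\in\Gamma_{s+1}$, and $(Ua,b)\in\Gamma_{s-1}$.
\item\label{it:dual} $\Gamma_{-s}(-K)$ is the orthogonal complement of $\Gamma_s(K)$ for the dot product on $R_k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $M_s/U^kM_s$ injects into the homology of the cone of $(v_s,h_s)$ reduced modulo $U^k$. So \eqref{it:height} follows from the long exact sequence of that cone. For \eqref{it:moves}, use the symmetry of $C$ exchanging $i$ and $j$, the inclusion $A_s\subset A_{s+1}$, and the map $U\colon A_s\to A_{s-1}$.

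Since $\CFK^\infty(-K)$ is dual to $C$, we have $M_{-s}(-K)=H_*(\operatorname{Hom}_R(A_s,R))$, with distinguished elements $v_s$ and $h_s$. By \eqref{it:height}, a pair $(a,b)$ lies in $\Gamma_{-s}(-K)$ exactly when $av_s+bh_s$ vanishes in
\[ H_*(\operatorname{Hom}_R(A_s,R_k))=\operatorname{Hom}_{R_k}(H_*(A_s/U^k),R_k). \]
The equality holds because $R_k$ is self-injective. This proves \eqref{it:dual}.
\end{proof}

\begin{lemma}\label{lem:split}
Fix $s$. If $\Gamma_s(K)=\Gamma_s(K')$ for every $k$, then $\cA_s(K)\simeq\cE_s\oplus T_s$ and $\cA_s(K')\simeq\cE_s\oplus T'_s$ for some triple $\cE_s$ and torsion complexes $T_s$, $T'_s$. These complexes can be taken to be zero when $|s|\geq\max\{g(K),g(K')\}$.
\end{lemma}

\begin{proof}
Write $(M,p,q)$ and $(M',p',q')$ for the two modules $M_s$ with their distinguished elements. Let $\rho\colon M'\to R_k$ be any homomorphism. By Lemma \ref{lem:Gamma}\eqref{it:height}, the rule $p\mapsto\rho(p')$, $q\mapsto\rho(q')$ is well defined on the submodule of $M/U^kM$ generated by $p$ and $q$. By self-injectivity, it extends to $M$. The same conclusion holds for $\rho\colon M'\to R$, since the extensions of its reductions modulo $U^k$ form an inverse system of nonempty finite sets.

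As $M'$ is a direct sum of cyclic modules, we obtain $\phi\colon M\to M'$ with $\phi(p)=p'$ and $\phi(q)=q'$. Replace $\phi$ by its component of degree zero, and construct $\psi\colon M'\to M$ in the same way. There are only finitely many degree zero endomorphisms of $M$ and of $M'$, so $(\psi\phi)^r$ and $(\phi\psi)^r$ are both idempotent for some $r\geq1$. Their images are graded summands $E\ni p,q$ and $E'\ni p',q'$, and $\phi$ restricts to an isomorphism $E\to E'$. The complementary summands have rank zero, and they vanish if $M$ and $M'$ are free.

A finitely generated free complex over $R$ is homotopy equivalent to a free resolution of its homology. Hence $A_s$ is, up to a shift, the cone of the map $(p,q)$ from $R^2$ to a resolution of $M$, and $(v_s,h_s)$ is the projection to $R^2$. The splittings of $M$ and $M'$ therefore give the required splittings of triples.
\end{proof}

Hom and Wan's argument uses the dimension of the span of the classes $y_s$ in $\HFhat$. We use all linear relations among these classes, modulo each power of $U$. Define ideals of $R_k$ by
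\[ I_s=\{a \mid (a,b)\in\Gamma_s \text{ for some } b\}, \qquad J_s=\{b\mid (0,b)\in\Gamma_s\}. \]
By Lemma \ref{lem:Gamma}\eqref{it:moves}, we have $I_s\subset I_{s+1}$, and the second projection of $\Gamma_s$ is $I_{-s}$.

\begin{proposition}\label{prop:partial}
Let $n\leq0$ and $s\geq0$.
\begin{enumerate}
\item\label{it:outer} If $2s>|n|$, then $X_n(K)$ determines $I_s$ and $J_s$.
\item\label{it:inner} If $2s\leq|n|$, then $X_n(K)$ determines $\Gamma_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the moment let $n$ have either sign. Let $\cK$ be the set of finitely supported sequences $(c_t)$ in $R_k$ such that $\sum c_ty_t\in U^k\HF^-(S^3_n(K))$. It is determined by the trace. By the long exact sequence of the cone of $D_n$ modulo $U^k$, a finitely supported sequence lies in $\cK$ if and only if
\begin{equation}\label{eq:kernel}
c_t=a_t+b_{t-n}\quad\text{for some family of pairs }(a_t,b_t)\in\Gamma_t,\ t\in\Z.
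\end{equation}

\eqref{it:outer} We claim that for $2s>|n|$, the $s$th coordinates of the elements of $\cK$ form the ideal $I_s$. If $n\neq0$, they form $I_s+I_{n-s}$, which equals $I_s$. If $n=0$, they form $\{a+b\mid(a,b)\in\Gamma_s\}$, which is contained in $I_s+I_{-s}=I_s$. The reverse inclusion holds because $I_s$ is generated by the first coordinate of a homogeneous element $(U^i,0)$ or $(U^i,U^{i+s})$ of $\Gamma_s$, and $1+U^s$ is a unit. This proves the claim.

Applying the claim to both orientations of the trace gives $I_s(K)$ and $I_s(-K)$. By Lemma \ref{lem:Gamma}\eqref{it:moves} and \eqref{it:dual}, the annihilator of $I_s(-K)$ is $J_s(K)$.

\eqref{it:inner} First let $n=s=0$. Then $\cK$ gives the ideal $\{a+b\mid (a,b)\in\Gamma_0\}$. The annihilator of the corresponding ideal for $-K$ is $\{c\mid(c,c)\in\Gamma_0(K)\}$. Each graded piece of $\Gamma_0$ is a subspace of $\F^2$ invariant under exchanging the coordinates, so it is zero, the diagonal, or $\F^2$. The two ideals distinguish these possibilities.

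Now let $n=-j<0$ and $2s\leq j$. We construct $r_t\in R_k^2$ such that
\begin{equation}\label{eq:fold}
ar_t+br_{t-j}\in\Gamma_s\qquad\text{for all } t \text{ and all }(a,b)\in\Gamma_t.
\end{equation}
Set $r_t=0$ for $t\not\equiv s$ mod $j$, and set $r_s=(1,0)$ and $r_{s-j}=(0,1)$. If $t>s$ and $(a,b)\in\Gamma_t$, then $(b,U^{t+s}a)$ and $(U^{t-s}a,b)$ lie in $\Gamma_s$ by Lemma \ref{lem:Gamma}\eqref{it:moves}. So for $t=s+j,s+2j,\dots$ we define
\[ r_t=\begin{cases}(0,U^{t+s}c)&\text{if } r_{t-j}=(c,0),\\ (U^{t-s}c,0)&\text{if } r_{t-j}=(0,c).\end{cases} \]
If $t\leq s-j$, then $t\leq -s$, and $(a,b)\in\Gamma_t$ implies that $(a,U^{s-t}b)$ and $(U^{-s-t}b,a)$ lie in $\Gamma_s$. So for $t=s-j,s-2j,\dots$ we define
\[ r_{t-j}=\begin{cases}(0,U^{s-t}c)&\text{if } r_t=(c,0),\\ (U^{-s-t}c,0)&\text{if } r_t=(0,c).\end{cases} \]
Then \eqref{eq:fold} holds, and $r_t=0$ for $|t|\gg0$. By \eqref{eq:kernel}, the map $(c_t)\mapsto\sum c_tr_t$ carries $\cK$ into $\Gamma_s$. Consequently $(a,b)\in\Gamma_s$ if and only if the sequence with $c_s=a$, $c_{s-j}=b$, and all other entries zero lies in $\cK$.
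\end{proof}

\section{Torsion and the reversed trace}\label{sec:torsion}

When $2s>|n|$, it remains to find the elements of $\Gamma_s$ of the form $(c,U^sc)$. Equivalently, we must decide how divisible the multiples of $e_s$ are in $M_s$. They may become more divisible in $\HF^-(S^3_n(K))$. We will use the reversed trace to cut out a submodule in which this does not happen. The use of successive exact triangles to pass from a trace to large surgeries follows Baldwin and Sivek \cite{BS}, who worked with $\HFhat$.

For $j\geq0$, write
\[ Y_j=S^3_{-j}(K),\qquad H_j=\HF^-(Y_j),\qquad y^j_s=F_{X_{-j},\s_s}(1), \]
and let $H_j[s]$ be the summand of $H_j$ in the $\spinc$ structure $\s_s|_{Y_j}$. Removing a ball from $-X_{-j}(K)$ gives a cobordism $\overline X_j$ from $Y_j$ to $S^3$. Let
\[ G^j_c\colon\HF^+(Y_j)\to\HF^+(S^3),\qquad c\equiv j \bmod 2, \]
be its map in the $\spinc$ structure whose Chern class evaluates to $c$ on the generator of $H_2$. The connecting homomorphism $\delta\colon\HF^+(Y_j)\to H_j$ has image $\Tor H_j$. Define
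\[ \Theta_j=\delta\Big(\bigcap_c\ker G^j_c\Big)\subset\Tor H_j. \]
This submodule splits along $\spinc$ structures. The isomorphism induced by a diffeomorphism of traces preserves $\Theta_j$ and the classes $y^j_s$ simultaneously.

\begin{proposition}\label{prop:torsion}
Let $j,s\geq0$, not both zero. For $c\in R$ and $k\geq1$,
\[ ce_s\in U^kM_s\quad\Longleftrightarrow\quad c\,(y^j_s+U^sy^j_{s-j})\in U^k\Theta_j. \]
\end{proposition}

We use the composition law, the blow-up formula, and the finiteness theorem for cobordism maps \cite{OS-4mfd}. We also use the following adjunction relation \cite[Theorem 3.1]{OS-symp}, \cite{Zemke}. Let $W$ be a cobordism with $b_1(W)=0$, and let $\Sigma\subset W$ be a closed, connected, oriented surface. Then
\begin{equation}\label{eq:adj}
\langle c_1(\s),[\Sigma]\rangle+[\Sigma]^2=2a\geq 2g(\Sigma)\quad\Longrightarrow\quad F_{W,\s}=U^aF_{W,\s+\PD[\Sigma]}.
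\end{equation}
The case $a>g(\Sigma)$ follows from the case of equality by adding trivial handles to $\Sigma$.

For $N>j$, let $Z_{N,j}$ be the cobordism from $Y_N$ to $Y_j$ given by $N-j$ meridians of $K$ with framing $-1$. Let $f$ be the sum of the maps induced by $Z_{j+1,j}$ over all $\spinc$ structures. In both the plus and the completed minus theories there is an exact triangle
\begin{equation}\label{eq:triangle}
\HF(S^3)\longrightarrow\HF(Y_{j+1})\xrightarrow{\ f\ }\HF(Y_j)\longrightarrow\HF(S^3),
\end{equation}
whose last map is induced by $\overline X_j$.

\begin{lemma}\label{lem:triangle}
The following hold.
\begin{enumerate}
\item\label{it:onto} For $j\geq0$, the map induced by $Z_{j+1,j}$ in each $\spinc$ structure carries $\Theta_{j+1}$ into $\Theta_j$, and $f(\Theta_{j+1})=\Theta_j$.
\item\label{it:inj} For $j\geq1$, the map $f\colon H_{j+1}\to H_j$ is surjective, and it is injective on torsion. For $j=0$, its image contains $\Tor H_0$.
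\item\label{it:large} For $j>2g(K)$, we have $\Theta_j=\Tor H_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{it:onto} We have $Z_{j+1,j}\cup\overline X_j\cong\overline X_{j+1}\#\CPbar$. Here the generator of $H_2(\overline X_j)$ is the sum of the generator of $H_2(\overline X_{j+1})$ and the exceptional class. Hence
\begin{equation}\label{eq:Gf}
G^j_c\circ f=\sum_{i\in\Z}U^{i(i+1)/2}\,G^{j+1}_{c+2i+1}.
\end{equation}
If $f$ is replaced by a single $\spinc$ summand, the right side is replaced by a subsum. Since $\delta$ commutes with cobordism maps, this proves the first assertion.

Suppose that $G^j_c(x)=0$ for all $c$. By exactness, $x=f(x')$ for some $x'\in\HF^+(Y_{j+1})$. Only finitely many of the classes $G^{j+1}_c(x')$ are nonzero. If any is nonzero, choose $d\geq 0$ maximal such that $U^dG^{j+1}_c(x')\neq0$ for some $c$, and then choose the largest such $c$. By \eqref{eq:Gf},
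\[ U^dG^j_{c+1}(x)=U^dG^{j+1}_c(x')+U^dG^{j+1}_{c+2}(x')\neq0, \]
a contradiction. So $\delta x'\in\Theta_{j+1}$ and $\delta x=f(\delta x')$.

\eqref{it:inj} For $j\geq1$, the modules $H_{j+1}$ and $H_j$ have ranks $j+1$ and $j$. Thus the first map $R\to H_{j+1}$ in \eqref{eq:triangle} is injective. It follows that $\ker f$ is torsion-free and that the last map is zero. For $j=0$, any map $H_0\to R$ kills torsion.

\eqref{it:large} The cobordism $\overline X_j$ contains a surface of genus $g(K)$ and square $j$. Given $\s$, orient the surface so that $c_1(\s)$ evaluates non-negatively on it. Repeated use of \eqref{eq:adj} writes the map for $\s$ as an arbitrarily large power of $U$ times another cobordism map. Every element of $\HF^+$ is killed by a power of $U$, so every $G^j_c$ is zero.
\end{proof}

We next separate the $\spinc$ structures. Put $\ell=N-j$. Then
\[ X_{-N}(K)\cup Z_{N,j}\cong X_{-j}(K)\,\#\,\ell\,\CPbar. \]
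Let $E_i$ be the exceptional class of the handle leading from $Y_{j+i}$ to $Y_{j+i-1}$. Orient these classes so that the generators for the two traces satisfy $\sigma_N=\sigma_j+\sum E_i$. Write $(t;k_1,\dots,k_\ell)$ for the $\spinc$ structure which is $\s_t$ on $X_{-j}(K)$ and has $\langle c_1,E_i\rangle=2k_i+1$. It restricts to $\s_{t+\sum k_i}$ on $X_{-N}(K)$. Every $\spinc$ structure on $Z_{N,j}$ is the restriction of one of these. Adding $\PD[\sigma_N]$ shows that
\begin{equation}\label{eq:shift}
(t;k_1,\dots,k_\ell)\quad\text{and}\quad(t-j;k_1-1,\dots,k_\ell-1)\quad\text{agree on }Z_{N,j}.
\end{equation}
Let $\pi_t\colon H_N[t]\to H_j[t]$ be the map induced by $Z_{N,j}$ with the structure $(t;0,\dots,0)$, extended by zero to $H_N$. By \eqref{eq:shift} and the blow-up formula,
\begin{equation}\label{eq:pi}
\pi_t(y^N_t)=y^j_t\qquad\text{and}\qquad\pi_t(y^N_{t-N})=y^j_{t-j}.
\end{equation}

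\begin{lemma}\label{lem:factor}
Let $N=j+\ell$ with $\ell\geq1$. In any $\spinc$ structure, the map induced by $Z_{N+\ell,j}$ has the form $U^a\pi_t\circ f'$, where $a\geq0$ and $f'$ is induced by $Z_{N+\ell,N}$ in some $\spinc$ structure.
\end{lemma}

\begin{proof}
Consider the structure $(t;k_1,\dots,k_{2\ell})$. For $i\neq i'$, the class $E_i-E_{i'}$ is represented by a sphere in $Z_{N+\ell,j}$, made of two cores and an annulus between parallel meridians. If $k_i>k_{i'}$, then \eqref{eq:adj} lets us replace $(k_i,k_{i'})$ by $(k_i-1,k_{i'}+1)$, at the cost of a factor $U^{k_i-k_{i'}-1}$.

When $k_i-k_{i'}\geq2$, this move lowers the sum of the squares of the entries. When $k_i-k_{i'}=1$, it exchanges the two entries. So we may assume that the entries take at most two consecutive values, and we may then reorder them freely. One value occurs at least $\ell$ times. After reordering and applying \eqref{eq:shift}, we have $k_1=\dots=k_\ell=0$. Now apply the composition law along the rational homology sphere $Y_N$.
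\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsion}]
Take $N=j+\ell$ much larger than $g(K)$ and $s$. For $-N/2<u\leq N/2$, the inclusion of the subcomplex $A_u\to B_u\oplus B_{u-N}$ into the corresponding summand of the cone of $D_{-N}$ is a quasi-isomorphism. We thus have relatively graded identifications
\[ (H_N[u],\,y^N_u,\,y^N_{u-N})=(M_u,\,p_u,\,q_u). \]
By Lemma \ref{lem:triangle}\eqref{it:large}, $\Theta_N=\bigoplus_u\Tor M_u$. By \eqref{eq:pi}, $\pi_s(e_s)=y^j_s+U^sy^j_{s-j}$. A torsion element lies in $U^kM_s$ if and only if it lies in $U^k\Tor M_s$. It therefore suffices to show that $\pi_s$ maps $\Tor M_s$ isomorphically onto a direct summand of $\Theta_j$.

By Lemma \ref{lem:triangle}\eqref{it:onto}, the sum of all maps induced by $Z_{N+\ell,j}$ carries $\Theta_{N+\ell}$ onto $\Theta_j$. Combining this with Lemma \ref{lem:factor} gives
\begin{equation}\label{eq:span}
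\Theta_j=\sum_{t\in\Z}\pi_t(\Theta_N).
\end{equation}

Suppose that $j\geq1$. We claim that, for $\ell$ large, $\pi_t$ vanishes on $\Tor M_u$ whenever $t=u+iN$ with $i\neq0$. We may assume that $|u|<g(K)$. By \eqref{eq:shift}, the structure $(u+i\ell;-i,\dots,-i)$ defines $\pi_t$, and it restricts to $\s_u$ on $X_{-N}(K)$. So $\pi_t$ shifts the degree of $p_u$ to a degree at most that of $y^j_{u+i\ell}$, which is
\[ \frac14-\frac{(2u+2i\ell+j)^2}{4j}. \]
This tends to $-\infty$ as $\ell\to\infty$, uniformly in $i\neq0$. The spaces $\Tor M_u$ and $\Tor H_j$ are finite-dimensional and independent of $\ell$, so the claim follows. Hence, by \eqref{eq:span}, the map
\[ \bigoplus_u\pi_u\colon\bigoplus_u\Tor M_u\longrightarrow\Theta_j \]
is surjective. Lemma \ref{lem:triangle}\eqref{it:onto} and \eqref{it:inj} give $\dim_\F\Theta_N=\dim_\F\Theta_j$, so it is an isomorphism.

Suppose that $j=0$ and $s>0$. The element $p_s+q_s=e_s+(1+U^s)q_s$ is not torsion. The mapping cone formula therefore gives $H_0[s]\cong M_s/R(p_s+q_s)$, which is finite-dimensional. Among the maps $\pi_t$, only $\pi_s$ has target $H_0[s]$. So Lemmas \ref{lem:triangle}\eqref{it:inj} and \ref{lem:factor} show that $\pi_s\colon M_s\to H_0[s]$ is surjective. It kills $p_s+q_s$ by \eqref{eq:pi}. Comparing dimensions, its kernel is exactly $R(p_s+q_s)$. Thus $\pi_s$ is injective on $\Tor M_s$, and by \eqref{eq:span} the image of $\Tor M_s$ is the summand $\Theta_0\cap H_0[s]$.
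\end{proof}

We now have all the information needed to recover $\Gamma_s$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $\Gamma_s(K)=\Gamma_s(K')$ for all $s$ and $k$. By Lemma \ref{lem:Gamma}\eqref{it:moves} and \eqref{it:dual}, we may assume that $n\leq0$ and $s\geq0$. By Proposition \ref{prop:partial}, we may further assume that $2s>|n|$, in which case the trace determines $I_s$ and $J_s$. By Lemma \ref{lem:Gamma}\eqref{it:height} and Proposition \ref{prop:torsion}, it also determines $\{c\mid(c,U^sc)\in\Gamma_s\}$.

Each graded piece of $R_k^2$ has dimension at most two. If it has dimension one, then $I_s$ or $J_s$ decides whether it lies in $\Gamma_s$. Otherwise it has basis $(U^i,0)$, $(0,U^{i+s})$, and $\Gamma_s$ meets it in a subspace $S\subset\F^2$. The three ideals determine the three rows of the following table, and these distinguish the five possibilities for $S$.
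\[
\begin{array}{l|ccccc}
S & 0&\langle(1,0)\rangle&\langle(0,1)\rangle&\langle(1,1)\rangle&\F^2\\ \hline
\text{first projection is nonzero}&\text{no}&\text{yes}&\text{no}&\text{yes}&\text{yes}\\
(0,1)\in S&\text{no}&\text{no}&\text{yes}&\text{no}&\text{yes}\\
(1,1)\in S&\text{no}&\text{no}&\text{no}&\text{yes}&\text{yes}
\end{array}
\]
Thus $\Gamma_s(K)=\Gamma_s(K')$ for either sign of $n$, and Lemma \ref{lem:split} gives the first assertion.

For the second, fix $i\in\Z/n\Z$. The corresponding summand of $\HF^-(S^3_n(K))$ is the direct sum of $\bigoplus_{s\equiv i}H_*(T_s)$ and the homology of the cone built from the $\cE_s$ with $s\equiv i$. This splitting respects the $\Z/2\Z$-gradings, up to a shift independent of $s$ and of the knot. The same holds for $K'$, and the two Floer modules are isomorphic. By the structure theorem for finitely generated $\Z/2\Z$-graded $R$-modules, we may cancel the common summand. So the two sums of torsion complexes have isomorphic homology, and hence are homotopy equivalent.
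\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:V}]
Adding a torsion complex does not change the image of $(v_s,h_s)$ on homology, over $R$ or over $R_k$. Over $R$, the image of $v_s$ determines $V_s$, and $\nu^+=\min\{s\mid V_s=0\}$. Over $R_k$, we have $\nu_k=\min\{s\mid I_s=R_k\}$. Finally, $\varep=0$ if and only if $\Gamma_0$ is the diagonal for $k=1$ \cite[Lemma 4.1]{HMP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HF}]
For $r=p/q$ with $q>0$, the mapping cone computing $\HF^+(S^3_r(K))$ is built from $q$ copies of each $\cA_s(K)$, tensored with $R[U^{-1}]/UR$ \cite{OS-integer,OS-rational}. It is therefore the sum of a cone built from the $\cE_s$ and $q$ copies of $\bigoplus_sT_s\otimes R[U^{-1}]/UR$. By Theorem \ref{thm:main}, both summands are the same for $K'$. For integral $r$, the trace maps are the inclusions of the $B_s$, which lie in the first summand. By \cite[Proposition 1.6]{NiWu}, the $d$-invariants depend only on the $V_s(K)$ when $r>0$, and only on the $V_s(-K)$ when $r<0$.
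\end{proof}

\section{Bounding the shake genus}\label{sec:shake}

\begin{proof}[Proof of Theorem \ref{thm:shake}]
Let $\Sigma\subset X_n(K)$ be a surface of genus $g$ representing $\sigma$. We show that $V_g(K)=0$, that is, $\nu^+(K)\leq g$. Reversing the orientation then gives $\nu^+(-K)\leq g$. The remaining assertions follow from $\tau\leq\nu^+$ \cite{HomWu} and from \cite[Proposition 3.11]{Hom-survey}. By \eqref{eq:adj},
\begin{equation}\label{eq:shake}
y_s=U^sy_{s+n}\qquad\text{for all }s\geq g.
\end{equation}

Suppose that $n\leq0$ and $(n,g)\neq(0,0)$. By \eqref{eq:shake} and Proposition \ref{prop:torsion}, we have $e_g\in U^kM_g$ for all $k$. So $e_g=0$, and $V_g=0$ by \eqref{eq:e}. If $n=g=0$, then $K$ is slice in a homology ball \cite{CR}. Hence $S^3_1(K)$ bounds a homology ball, and $V_0=0$.

Suppose that $0<n\leq2g$. Iterating \eqref{eq:shake} shows that $y_g$ is divisible by every power of $U$, so $y_g=0$. Looking at the coordinate $B_g$ of the mapping cone, we get $1\in U^{V_g}R+U^{V_{n-g}}R$. Since $V_{n-g}\geq V_g$, it follows that $V_g=0$.

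Suppose that $n>2g$. Here we use correction terms, as in Rasmussen's slice genus bound \cite{Rasmussen}. The exterior of a tubular neighborhood $N(\Sigma)$ has $b_1=0$ and zero intersection form, and $\s_g$ is torsion on it. By \cite[Lemma 9.17]{OS-abs}, the circle bundle $-\partial N(\Sigma)$ has standard $\HF^\infty$, and in this $\spinc$ structure its bottom correction term is $d_b=\frac14-\frac{g^2}{n}-\frac n4$. Remove an arc joining the two boundary components of the exterior. The inequality $c_1^2+b_2^-\leq4d_b(\partial)+2b_1(\partial)$ for negative semidefinite manifolds with $b_1=0$ \cite[Theorem 9.15]{OS-abs} now gives
\[ d(S^3_n(K),\s_g)\geq-d_b-g=\frac{(n-2g)^2-n}{4n}. \]
By \cite[Proposition 1.6]{NiWu}, the left side equals the right side minus $2V_g$. So $V_g=0$.
\end{proof}

\section{Exotic traces}\label{sec:exotic}

\subsection{Yasui's pairs}
View $P=P_{0,m}$ as a knot in $S^3$, where it is unknotted. Let $D$ be a meridian disk of the solid torus, placed at the box labeled $n$ in \cite[Figure 1]{HW}, and let $\eta=\partial D$. Number the three strands of $P$ through $D$ from the inside out. Strand $1$ runs in the opposite direction to strands $2$ and $3$.

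As a diagram on the $2$-sphere, $P$ is a circle containing strand $2$, with one twisted finger on each side. The inner finger has strand $1$ as its tip and has two positive crossings, which form the clasp. The outer finger has strand $3$ as its tip and has $2m+1$ crossings, counted with sign.

Let $Y$ be the homology sphere given by $0$-surgery on both components of $P\cup\eta$. It bounds the contractible manifolds $W$ and $W'$ obtained by putting a dot on $\eta$ and on $P$, respectively. Let $\gamma\subset Y$ be a meridian of $\eta$.

\begin{lemma}[{\cite[Section 3 and proof of Lemma 4.3]{Yasui}}]\label{lem:Yasui}
For all $K$, $m$, and $n$, the manifolds $X=X_n(P_{n,m}(K))$ and $X'=X_n(Q_{n,m}(K))$ are obtained from $W$ and $W'$, respectively, by attaching an $n$-framed $2$-handle along $\gamma\#K$. They are homeomorphic.
\end{lemma}

\subsection{Exotic pairs}
We first obstruct diffeomorphisms that fix the boundary.

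\begin{lemma}\label{lem:relative}
Let $m\geq0$ and $n<2\tau(K)$. Let $W''$ be a contractible manifold with boundary $Y$ in which $\gamma$ bounds a smooth disk, and let $X''$ be the result of attaching an $n$-framed $2$-handle to $W''$ along $\gamma\#K$. Then no diffeomorphism $X''\to X$ is the identity on the boundary.
\end{lemma}

\begin{proof}
For an oriented knot $J\subset Y$, let $\cF_t(J)\subset\HFhat(Y)$ be the subspace of classes represented in Alexander filtration at most $t$. Let $x,x''\in\HFhat(Y)$ be the images of the generator of $\HFhat(S^3)$ under the maps induced by $W$ and $W''$. Since $\gamma$ is slice in $W''$, the relative adjunction inequality \cite{HR} gives $x''\in\cF_0(\gamma)$ for either orientation of $\gamma$.

The pattern $P_{0,m}$ has a Legendrian front with $\tb=2$ and $\rot=0$ \cite[proof of Theorem 4.1]{Yasui}. One stabilization gives a Stein diagram for $W$ whose $2$-handle has rotation number $\pm1$. Let $c\colon\HFhat(Y)\to\F$ be pairing with the contact invariant of the boundary. Then $c(x)=1$ \cite{Plamenevskaya}.

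Realize $\gamma$ as a horizontal Legendrian arc running once over the $1$-handle. Its contact framing is the $0$-framing, which is its Seifert framing in $Y$. Since $\gamma$ is homologous in $S^1\times S^2$ to the attaching circle of the $2$-handle, its rotation number in $Y$ is $\pm1$. Orient $\gamma$ so that it is $+1$. Hedden's inequality \cite{Hedden} says that if $c$ is nonzero on $\cF_t(J)$, then $\tb(J)+\rot(J)\leq2t-1$. Applied to $\gamma$ and to its reverse $\gamma^r$, it shows that
\[ c\ \text{ vanishes on }\ \cF_0(\gamma)\ \text{ and on }\ \cF_{-1}(\gamma^r). \]
In particular, $c(x'')=0$.

Write $\tau=\tau(K)$, and consider the hat mapping cone for $n$-surgery on $J=\gamma\#K$ \cite{OS-integer}. Here $H_*(B_t)=\HFhat(Y)$, and the inclusion of $B_t$ induces the $2$-handle cobordism map $F_t$. By their definitions, $v_t$ and $h_t$ have images on homology contained in $\cF_t(J)$ and $\cF_{-t}(J^r)$. The K\"unneth formula then gives
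\[ \im (v_\tau)_*\subset\cF_0(\gamma),\qquad \im (h_{\tau-n})_*\subset\cF_{n-2\tau}(\gamma^r)\subset\cF_{-1}(\gamma^r). \]
So applying $c$ to the coordinate $H_*(B_\tau)$ defines a functional on the cokernel of $(D_n)_*$. It takes the value $1$ on $F_\tau(x)$ and the value $0$ on every $F_t(x'')$. A diffeomorphism fixing the boundary would force $F_\tau(x)=F_t(x'')$ for some $t$.
\end{proof}

To handle arbitrary diffeomorphisms, we use the JSJ decomposition of the boundary, as is done for Mazur manifolds in \cite{HMP}.

\begin{proof}[Proof of Theorem \ref{thm:Yasui}\eqref{it:exotic}]
For the unknot, this is the case $n<0$ of \cite[Theorem 1.3(1)]{HW}; see also \cite[Theorem 1.3]{RW}. So let $K$ be nontrivial, with exterior $E_K$, and let $M$ be the exterior of $\gamma$ in $Y$. By Lemma \ref{lem:Yasui}, the manifold $X$ is obtained by gluing $W$ to $B^4$ along solid tori $N(\gamma)=N(K)$, and likewise for $X'$ and $W'$. Their common boundary is $M\cup E_K$.

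We claim that $M$ is hyperbolic. It is obtained from the exterior of $P\cup\eta$ by $0$-filling along $P$. This is a two-bridge link of linking number one and determinant $32m+14$ (see \cite[Section 3]{ST}). It is therefore not a torus link, and so it is hyperbolic. By \cite[Theorem 1.1]{Ichihara}, filling one component of a hyperbolic two-bridge link produces no essential sphere or disk. It produces an essential torus only for a link $L_{[2w,v,2u]}$ and the slope $-w-u$. If that slope is $0$, the linking number $\pm w\pm u$ is even. So $M$ is hyperbolic or Seifert fibered. Now $M$ is a homology solid torus with an $S^1\times S^2$ filling. If it were Seifert fibered, it would fiber over the circle, and this filling would force the fiber to be a disk. This proves the claim.

By Property R \cite{Gabai}, $M$ is not a knot exterior in $S^3$, and hence does not embed in $S^3$. Every other JSJ piece of $M\cup E_K$ does embed in $S^3$. So if $\Phi\colon X'\to X$ is a diffeomorphism, we may assume after an isotopy that its boundary map $\phi$ preserves $M$ and $E_K$. By \cite{GL}, $\phi$ preserves the meridional slope, so it extends over the solid torus $N(\gamma)=N(K)$. This gives a diffeomorphism $\phi_1$ of $Y$ preserving $\gamma$, and a diffeomorphism of $S^3$. The latter extends over $B^4$ by Cerf's theorem.

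Let $W''$ be $W'$ with its boundary identified with $Y$ by $\phi_1$. We have constructed a diffeomorphism $\Psi\colon X'\to X''$ with boundary map $\phi$. The knot $\gamma$ bounds the cocore of the $2$-handle of $W'$, so it is slice in $W''$. Then $\Phi\circ\Psi^{-1}$ contradicts Lemma \ref{lem:relative}.
\end{proof}

\subsection{Diffeomorphic pairs}
The remaining parts of Theorem \ref{thm:Yasui} come from the Whitney trick. We refer to \cite[Chapter 1]{FQ} for Whitney framings and boundary twisting.

\begin{proof}[Proof of Theorem \ref{thm:Yasui}\eqref{it:m} and \eqref{it:slice}]
Let $Z$ be obtained from $B^4$ by attaching $2$-handles along $\eta$, $P$, and $\gamma\#K$, with framings $0$, $0$, and $n$. Take a collar $S^3\times[0,3]$ of $\partial B^4=S^3\times\{0\}$, and a disk $\Delta\subset S^3$ bounded by $P$. The disks
\[ \eta\times[0,1]\ \cup\ D\times\{1\}\qquad\text{and}\qquad P\times[0,2]\ \cup\ \Delta\times\{2\} \]
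and the cores of the handles form spheres $S_\eta$ and $S_P$ of square zero. By Lemma \ref{lem:Yasui}, surgery on $S_\eta$ gives $X$ and surgery on $S_P$ gives $X'$. The spheres meet in three points, one for each strand.

It suffices to cancel two of these points by an isotopy. Indeed, a neighborhood of the two spheres is then a punctured $S^2\times S^2$, and either surgery replaces it by a ball.

Let $\beta\subset D$ be one of three arcs: the straight arc from strand $1$ to strand $2$, or an arc from strand $1$ to strand $3$ passing over or under strand $2$. In each case the theta-curve $P\cup\beta$ is planar. To see this, untwist both fingers of $P$ by rotating their tips, which only twists $\beta$ about its own axis. What remains is a round circle with an arc crossing it at most once. We may therefore choose $\Delta$ to contain $\beta$ as a properly embedded arc. Then $\beta\times[1,2]$ is an embedded Whitney disk for two intersection points of opposite sign, and its interior misses both spheres.

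The obstruction to framing this disk is the twisting between two bands with core $\beta$: the band normal to $D$, and the band contained in $\Delta$. Surgery on $P$ along the second band gives an unlink. Let $\lambda$ be the linking number of the link obtained from the first band. A full twist in the band changes the linking number by one. So the relative Euler number of the Whitney disk is $\kappa\lambda$, where $\kappa=\pm1$ depends only on orientation conventions.

For the straight arc, the two components cross only at the clasp, so $\lambda=1$. For the other two arcs, they cross at the clasp, in the outer finger, and once more where the band passes strand $2$. Thus $2\lambda=2+(2m+1)\pm1$. The three arcs therefore give
\[ \lambda=1,\qquad\lambda=m+1,\qquad\lambda=m+2. \]
If $m=-1$ or $m=-2$, one of the Whitney disks is framed, and the Whitney move proves \eqref{it:m}.

Now suppose that $K$ is slice. We may take $\gamma\#K$ to lie in a small ball meeting $\eta$ in an arc and missing $P$. The core of its handle, a concordance to $\gamma$ over this ball, and a meridian disk of $\eta$ at depth less than $1$ form a sphere $S_K$ of square $n$. It meets $S_\eta$ once, and it misses $S_P$ and the Whitney disk.

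Perform one boundary twist of the Whitney disk along $S_\eta$. This changes the Euler number by either of $\pm1$, as we choose, and creates one interior intersection with $S_\eta$. Remove that intersection by Norman's trick: tube the disk to $S_K$ along an arc in $S_\eta$ which avoids $S_P$ and the Whitney circle. The result is an embedded Whitney disk with interior disjoint from $S_\eta\cup S_P$ and with Euler number $\kappa\lambda\pm1+n$. Hence $X\cong X'$ whenever $n=-\kappa\lambda\pm1$.

If $\kappa$ were $+1$, then taking $\lambda=1$, $n=-2$, $m=0$, and $K$ the unknot would contradict \eqref{it:exotic}. So $\kappa=-1$. The values $n=\lambda\pm1$ are exactly those listed in \eqref{it:slice}.
\end{proof}

\begin{remark}\label{rem:check}
Here is the check promised in Remark \ref{rem:compare}. Let $n>0$ and $J=P_{n,m}(O)$. This knot is obtained from the unknot $P$ by $n$ positive full twists on strands of algebraic count one. So $\nu(J)\leq0$ by the twist inequality in \cite[Section 2]{HMP}. The knot $-J$ is unknotted by changing a negative crossing of the clasp. So $\nu(-J)\leq\nu^+(-J)=0$ by the crossing change inequality for $\nu^+$ \cite{BCG}. Since $\nu(J)+\nu(-J)=|\varep(J)|$, we conclude that $\varep(J)=0$.
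\end{remark}

\end{document}
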